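\documentclass[reqno,12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{Remarks}{Remarks}

\newcommand{\fl}[1]{\lfloor#1\rfloor}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\bm}{\mathbf m}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bL}{\mathbf L}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
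\newcommand{\bX}{\mathbf X}
\newcommand{\bid}{\mathbf 1}
\newcommand{\bnull}{\mathbf 0}
\newcommand{\ep}{\varepsilon}
\newcommand{\bep}{{\boldsymbol\varepsilon}}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\bbe}{{\boldsymbol\beta}}
\newcommand{\brho}{{\boldsymbol\rho}}
\newcommand{\bet}{{\boldsymbol\eta}}
\DeclareMathOperator{\Li}{Li}

\begin{document}

\title[Mirror maps of all orders]{Polar parts at roots of unity and
integrality of Taylor coefficients of mirror maps of all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krattenthaler and Rivoal proved that the multi-variable mirror maps
attached to products of multinomial coefficients have integral Taylor
coefficients, and Delaygue determined all integral factorial ratios with
this property. These maps come from the terms of degree one in the
Frobenius deformation of a GKZ series. The terms of degree $k$ lead to
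mirror-type maps of order $k$; in one variable, these are exponentials
of integrated Yukawa couplings. To every balanced integral factorial
ratio, in any number of variables, we attach an explicit
$\kappa\in\{0,1,\dots,\infty\}$, and we prove that the maps of order at
most $k$ have integral Taylor coefficients if and only if $k\le\kappa$.
Delaygue's criterion is the case $k=1$. For products of multinomial
coefficients we have $\kappa=\infty$, so that integrality holds to all
orders. We also find the exact range of validity of the theorem of
Krattenthaler and Rivoal, and we prove a dilogarithmic criterion in
order two. Instead of $p$-adic formal congruences, our proofs of
integrality use the poles of a $q$-series at roots of unity, and they
treat all primes at once.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Dwork's formal congruences \cite{dwork} control the denominators of
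$\exp(G/F)$, where $F$ and $G+\log(z)F$ solve a hypergeometric
differential equation. They underlie the integrality theorems for
one-variable mirror maps of Lian and Yau \cite{lianyau}, Zudilin
\cite{zud}, Krattenthaler and Rivoal \cite{kr1}, and Delaygue, Rivoal
and Roques \cite{drr}. In \cite{kr}, Krattenthaler and Rivoal carried
this theory over to several variables, and thereby proved a conjecture
of Batyrev and van Straten \cite{bvs} for products of multinomial
coefficients. Delaygue \cite{dela} then gave a necessary and sufficient
condition for arbitrary integral factorial ratios. For more recent work
on toric mirror maps, see \cite{as,bs,ghhps}.

These results concern solutions with a single logarithm. Yukawa
couplings are built from solutions with higher powers of logarithms,
and here less is known. The $p$-adic approach of Kontsevich, Schwarz and
Vologodsky \cite{ksv} has been made explicit by Beukers and Vlasenko
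\cite{bv} for some one-parameter families, with the small primes left
out. For a smooth Calabi--Yau complete intersection, one can also
combine the mirror theorem \cite{giv} with the integrality of
Gopakumar--Vafa invariants, proved by Ionel and Parker \cite{ip}.
Neither method says which factorial ratios enjoy integrality beyond the
first order. The purpose of the present paper is to answer this
question, for every order and any number of variables.

\subsection{Polar parts at roots of unity}\label{ssec:method}

Our proofs of integrality consist of four steps:
\begin{enumerate}
\item[(Q1)] factorials are replaced by $q$-shifted factorials, which
produces a series with coefficients in the ring
$\cA=\Z[q^{\pm1}][(1-q^l)^{-1}:l\ge1]$;
\item[(Q2)] this series is expanded at every root of unity
(Lemma~\ref{lem:local});
\item[(Q3)] $q$-difference operators are applied in order to isolate
terms with known polar parts (Lemmas~\ref{lem:lead} and
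\ref{lem:basis});
\item[(Q4)] integrality is read off from these polar parts
(Theorem~\ref{theo:polar}).
\end{enumerate}

The idea comes from quantum $K$-theory. The series in (Q1) is modelled
on Givental's $q$-hypergeometric functions and his reconstruction
formula \cite{givK}. For a smooth variety, Givental and Tonita \cite{gt}
showed that the expansion of such a series at $q=1$ governs its
expansions at the other roots of unity. The resulting connection with
Gopakumar--Vafa invariants was conjectured in \cite{jm,gs} and proved by
Chou and Lee \cite{cl}. Integrality of dilogarithmic expansions was
deduced from $q$-series by Kontsevich and Soibelman \cite{ks}, and the
leading term in (Q2) is a $q$-Lucas congruence of the kind studied in
\cite{abdj}. We use no result of these papers. A general factorial
ratio comes with no smooth variety, and we carry out (Q2) by direct
computation.

We write $\bz=(z_1,\dots,z_d)$, $\bz^\bm=z_1^{m_1}\cdots z_d^{m_d}$,
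$|\bm|=m_1+\dots+m_d$, and $\bz^r=(z_1^r,\dots,z_d^r)$ for an integer
$r$. Inequalities between vectors are meant componentwise, $\bid_i$ is
the $i$-th unit vector, and $\bbe$ always runs over
$\Z_{\ge0}^d\setminus\{\bnull\}$. As usual,
$\Li_s(x)=\sum_{l\ge1}x^l/l^s$. The following theorem takes the place of
the lemma of Dieudonn\'e and Dwork.

\begin{theo}\label{theo:polar}
Let $s\ge1$ be an integer, and let $W\in\C[[\bz]]$ with $W(\bnull)=0$.
The following are equivalent:
\begin{enumerate}
\item[$(i)$] $W=\sum_\bbe\lambda_\bbe\Li_s(\bz^\bbe)$ with integers
$\lambda_\bbe$;
\item[$(ii)$] there exist $\omega\in\cA[[\bz]]$ and $B\in\C[[\bz]]$,
with $B=0$ if $s=1$, such that, for all $r\ge1$ and all roots of unity
$\zeta$ of order $r$, we have, coefficientwise as $h\to0$,
\begin{equation}\label{eq:polar}
\omega\big|_{q=\zeta e^h}=\frac{(s-1)!\,W(\bz^r)}{(rh)^s}
+\frac{r^{s-2}B(\bz^r)}{h}+O(1).
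\end{equation}
\end{enumerate}
\end{theo}

For $s=1$, Property~$(i)$ says that
$\exp W=\prod_\bbe(1-\bz^\bbe)^{-\lambda_\bbe}$ lies in $\Z[[\bz]]$.

\subsection{Factorial ratios and their mirror-type maps of all orders}
\label{ssec:main}

Let $n\ge d\ge1$ and $\bep=(\ep_1,\dots,\ep_n)$. We embed $\R^d$ in
$\R^n$ by appending zeros. Fix two finite lists $(\be)$ and $(\bff)$ of
vectors in $\Z^n$. Throughout the paper, we assume that
\begin{equation}\label{eq:balance}
e_i\ge0\ \text{ for all }\be,\qquad
\sum_\be e_i=\sum_\bff f_i\qquad(i=1,\dots,d).
\end{equation}
With $(u)_N=\Gamma(u+N)/\Gamma(u)$ for $N\in\Z$, we define, for
$\bx\in\R_{\ge0}^d$,
$$
Q(\bx;\bep)=\frac{\prod_\be(1+\be\cdot\bep)_{\fl{\be\cdot\bx}}}
{\prod_\bff(1+\bff\cdot\bep)_{\fl{\bff\cdot\bx}}},\qquad
\Delta(\bx)=\sum_\be\fl{\be\cdot\bx}-\sum_\bff\fl{\bff\cdot\bx}.
$$
Thus $Q(\bx;\bep)$ is a rational function of $\bep$, regular at
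$\bep=\bnull$, and its degree is Landau's function $\Delta(\bx)$. Let
$$
\Phi(\bz;\bep)=\sum_{\bm\in\Z_{\ge0}^d}Q(\bm;\bep)\,\bz^\bm,\qquad
F(\bz)=\Phi(\bz;\bnull).
$$
The converse parts of our theorems require the sign condition
\begin{equation}\tag{S}\label{eq:S}
\be\ge\bnull,\qquad f_i\ge0\ \ (i\le d),\qquad f_i\le0\ \ (i>d)
\qquad\text{for all }\be\text{ and }\bff.
\end{equation}
Under \eqref{eq:S}, the coefficients of $F$ are the factorial ratios
$\prod_\be(\be\cdot\bm)!/\prod_\bff(\bff\cdot\bm)!$. If $n=d$, then
$\Phi$ is the usual Frobenius deformation of $F$, and \eqref{eq:S} is
the setting of \cite{dela}. The additional parameters
$\ep_{d+1},\dots,\ep_n$ allow us to deform factorials individually.

We write $[X]_j$ for the homogeneous part of degree $j$ in $\bep$ of a
series $X$, and $O(\bep^j)$ for terms of degree at least $j$. A
polynomial $D\in\Q[[\bz]][\xi_1,\dots,\xi_n]$ acts on $\Phi$ as a
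differential operator:
$$
D\star\Phi=\sum_{\bm\ge\bnull}D(\bz;\bep+\bm)\,Q(\bm;\bep)\,\bz^\bm.
$$
Consider the map which sends a polynomial $D$ of degree at most $j$ to
the truncation of $D\star\Phi$ in degrees at most $j$. It is
$\Q[[\bz]]$-linear, and modulo $z_1,\dots,z_d$ it is the substitution
$\bxi\mapsto\bep$. Hence it is bijective. So, for each
$\bb\in\Z_{\ge0}^n$, there is a unique $D_\bb$ of degree at most $|\bb|$
such that $D_\bb\star\Phi$ has the form
\begin{equation}\label{eq:Omega}
D_\bb\star\Phi=\bep^\bb+\sum_{|\bc|=|\bb|+1}
\Omega_{\bb,\bc}(\bz)\,\bep^\bc+O(\bep^{|\bb|+2}).
\end{equation}
We have $D_\bb(\bnull;\bxi)=\bxi^\bb$ and $\Omega_{\bb,\bc}(\bnull)=0$.
We call
$$
M_{\bb,\bc}(\bz)=\exp\big(\Omega_{\bb,\bc}(\bz)\big),\qquad
|\bb|=k-1,\quad|\bc|=k,
$$
the {\it mirror-type maps of order $k$}. Those of order one are
$M_i:=M_{\bnull,\bid_i}=\exp(G_i/F)$, where $G_i$ is the coefficient of
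$\ep_i$ in $\Phi$. In particular, $w_i=z_iM_i(\bz)$, $i=1,\dots,d$, are
the {\it canonical coordinates}. The relation between the maps of higher
order and Yukawa couplings is recalled in Subsection~\ref{ssec:cons}.

As $\bx$ ranges over $[0,1)^d$, only finitely many functions
$Q(\bx;\bep)$ occur. We put
$$
\kappa=\min\big\{\Delta(\bx):\bx\in[0,1)^d,\
Q(\bx;\bep)\text{ is not a polynomial in }\bep\big\},
$$
with $\min\emptyset=\infty$. Our main result is the following criterion.

\begin{theo}\label{theo:main}
Let $k$ be a positive integer.
\begin{enumerate}
\item[$(i)$] If $k\le\kappa$, then all mirror-type maps of order $k$ lie
in $\Z[[\bz]]$.
\item[$(ii)$] Assume \eqref{eq:S} and $0\le\kappa<k$. If $n=1$, assume
also that $k=\kappa+1$. Then, for every sufficiently large prime $p$,
some mirror-type map of order $k$ does not lie in $\Z_p[[\bz]]$.
\end{enumerate}
\end{theo}

\begin{Remarks}
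(a) We have $\kappa\ge0$ if and only if $\Delta\ge0$ on $[0,1)^d$. Under
\eqref{eq:S}, this is equivalent to $F\in\Z[[\bz]]$ by Landau's theorem
\cite{landau}. Hence, under \eqref{eq:S}, {\it the series $F$ and the
maps of orders $1,\dots,k$ all have integral Taylor coefficients if and
only if $\kappa\ge k$.}

(b) Assume \eqref{eq:S}, $n=d$, and that the two lists are disjoint.
Delaygue's condition \cite{dela} is that $\Delta(\bx)\ge1$ whenever
$\bx\in[0,1)^d$ and $\bv\cdot\bx\ge1$ for some $\bv$ in one of the
lists. At such a point $Q(\bx;\bep)$ is not constant, since the factor
$1+\bv\cdot\bep$ with maximal $\bv\cdot\bx$ cannot cancel. At all other
points $Q(\bx;\bep)=1$. So his condition is equivalent to $\kappa\ge1$,
and the case $k=1$ is a new proof of his criterion.

(c) Part~$(ii)$ is false without \eqref{eq:S}. Let $n=d=1$, let the
first list be empty, and let the second one be $(2,-2)$. Then
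$Q(\frac12;\ep)=-2\ep/(1+2\ep)$ and $\kappa=0$. However,
$Q(m;\ep)=\ep/(\ep+m)$, and so $M_1=1/(1-z)$.

(d) For $n=1$, we do not decide whether the failure in order $\kappa+1$
persists in each single higher order.
\end{Remarks}

In order two there is a stronger statement, in which $\Li_1$ is replaced
by $\Li_2$.

\begin{theo}\label{theo:dilog}
Define quadratic forms $\lambda_\bbe(\bep)$ by
$$
[\log\Phi(\bz;\bep)]_2=\sum_\bbe\lambda_\bbe(\bep)\Li_2(\bw^\bbe),
$$
where $\bw=(w_1,\dots,w_d)$ are the canonical coordinates. If
$\kappa\ge2$, then $\lambda_\bbe\in\Z[\bep]$ for all $\bbe$. If
\eqref{eq:S} holds and $\kappa=1$, then, for every sufficiently large
prime $p$, some $\lambda_\bbe$ does not lie in $\Z_p[\bep]$.
\end{theo}

We now turn to the family of \cite{kr}. For
$\bL,\bN^{(1)},\dots,\bN^{(J)}\in\Z_{\ge0}^d$, let
$$
B_\bN(\bm)=\prod_{j=1}^J\frac{(\bN^{(j)}\cdot\bm)!}
{\prod_{i=1}^dm_i!^{N_i^{(j)}}},\quad
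F_\bN=\sum_{\bm\ge\bnull}B_\bN(\bm)\bz^\bm,\quad
G_{\bL,\bN}=\sum_{\bm\ge\bnull}H_{\bL\cdot\bm}B_\bN(\bm)\bz^\bm,
$$
where $H_m=\sum_{l=1}^m1/l$. The main theorem of Krattenthaler and
Rivoal \cite[Theorem~2]{kr} states that
$\exp(G_{\bL,\bN}/F_\bN)\in\Z[[\bz]]$ if $\bL\le\bN^{(1)}$. To place it
in our setting, take $n=d+1$. Let $(\be)$ consist of $(\bL,1)$ and the
vectors $(\bN^{(j)},0)$. Let $(\bff)$ consist of $(\bL,0)$ and, for each
$i\le d$, of $\sum_jN_i^{(j)}$ copies of $\bid_i$. Then $F=F_\bN$ and
$M_{d+1}=\exp(G_{\bL,\bN}/F_\bN)$.

\begin{coro}\label{cor:KR}
For these lists, the following assertions hold.
\begin{enumerate}
\item[$(i)$] If $\bL$ is zero, a unit vector, or one of the
$\bN^{(j)}$, then the mirror-type maps of all orders lie in
$\Z[[\bz]]$.
\item[$(ii)$] If $\bL\le\bN^{(j)}$ for at least $k$ indices $j$, then
the mirror-type maps of orders $1,\dots,k$ lie in $\Z[[\bz]]$.
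\item[$(iii)$] We have $\exp(G_{\bL,\bN}/F_\bN)\in\Z[[\bz]]$ if and only
if $\bL\le\bv$ for some $\bv$ in the convex hull of
$\bN^{(1)},\dots,\bN^{(J)},\bid_1,\dots,\bid_d$. Otherwise, this series
lies in $\Z_p[[\bz]]$ for only finitely many primes $p$.
\end{enumerate}
\end{coro}

The theorem of Krattenthaler and Rivoal is the case $k=1$ of $(ii)$.

Section~\ref{sec:outline} reduces Theorem~\ref{theo:main} to
Theorem~\ref{theo:polar} and four lemmas, and
Sections~\ref{sec:polar}--\ref{sec:converse} complete its proof.
Theorem~\ref{theo:dilog} and Corollary~\ref{cor:KR} are proved in
Sections~\ref{sec:dilog} and \ref{sec:cor}.

\subsection{Consequences of Theorems~\ref{theo:main} and
\ref{theo:dilog}}\label{ssec:cons}

We illustrate the results by some examples.

\medskip
(1) For the ratio $(3m_1+3m_2)!/(m_1!^3m_2!^3)$ of \cite{bvs}, with
$n=d=2$, we have $\kappa=\infty$. We obtain $k(k+1)$ integral series of
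order $k$, for every $k$. The two series of order one are those of
\cite{kr}. As in that paper, integrality survives any specialisation
such as $z_1=z_2$.

Corollary~\ref{cor:KR}$(iii)$ gives new cases already in order one. For
instance, $\bL=(2,2)$ is admissible for $\bN^{(1)}=(3,1)$ and
$\bN^{(2)}=(1,3)$. Both \cite{kr} and \cite{dela} require $\bL$ to be
bounded by a single vector of the lists.

\medskip
(2) Let $n=d=1$ and $\theta=z\frac d{dz}$. Put
$\alpha_k=1+\theta\Omega_{k-1,k}$. By \eqref{eq:Omega}, we have
$D_k\star\Phi=\alpha_k^{-1}(\ep+\theta)(D_{k-1}\star\Phi)$. So the
$\alpha_k$ are the series produced by the iteration of Zagier and Zinger
\cite{zz}; up to inversion, they are the structure series of
\cite{bogner}. The Yukawa couplings are
$$
Y_k=\frac{\alpha_{k+1}}{\alpha_1}=w\frac d{dw}\log\big(zM_{k,k+1}\big).
$$
For $1\le k<\kappa$, Theorem~\ref{theo:main} shows that
$Y_k=1+\sum_{m\ge1}\lambda_{k,m}\,mw^m/(1-w^m)$ with integers
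$\lambda_{k,m}$. Maximal unipotent monodromy is not required.

\medskip
(3) Every value of $\kappa$ occurs, so that the conditions for different
orders are all distinct. For $k\ge0$, consider
$$
Q(m;0)=\frac{((2k+3)m)!}{(2m)!\,m!^{2k+1}}.
$$
For $x<\frac12$, the function $Q(x;\ep)$ is a polynomial. For
$\frac12\le x<1$, it has the denominator $1+2\ep$, which does not cancel
because $2k+3$ is odd. Hence $\kappa=\Delta(\frac12)=k$. The maps of
orders $1,\dots,k$ are integral, whereas almost all primes occur in the
denominators of the map of order $k+1$.

\medskip
(4) Theorem~\ref{theo:dilog} yields an analogue of \cite[Theorem~2]{kr}
for $H_m^{(2)}=\sum_{l=1}^m1/l^2$. Suppose that $\bL$ is a unit vector,
or that $\bL\le\bN^{(j)}$ for two indices $j$. Then
$$
\frac1{F_\bN(\bz)}\sum_{\bm\ge\bnull}
H^{(2)}_{\bL\cdot\bm}B_\bN(\bm)\bz^\bm
=\sum_\bbe\lambda_\bbe\Li_2(\bw^\bbe)\qquad
\text{with }\lambda_\bbe\in\Z.
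$$
Indeed, take $n=d+2$ and start from the lists which define $B_\bN$.
Adjoin $(\bL,1,0)$ and $(\bL,0,1)$ to the first, and two copies of
$(\bL,0,0)$ to the second. If $\bx\in[0,1)^d$ and $Q(\bx;\bep)$ is not a
polynomial, then $\bL\cdot\bx\ge1$, and hence $\Delta(\bx)\ge2$. So
$\kappa\ge2$. The left-hand side above is the value of $-[\log\Phi]_2$
at $\bep=(0,\dots,0,1,-1)$.

\medskip
(5) Our integrality assertions allow negative entries in the vectors
$\bff$. If $\sum_{i\le d}\max\{f_i,0\}\le1$ for every $\bff$, then
$\fl{\bff\cdot\bx}\le0$ on $[0,1)^d$, and therefore $\kappa=\infty$.
This applies to the resolved octic in $\mathbb P(1,1,2,2,2)$, for which
$\be=(4,0)$, and the vectors $\bff$ are $(1,-2)$, three copies of
$(1,0)$, and two copies of $(0,1)$.

\section{Outline of the proof of Theorem~\ref{theo:main}}
\label{sec:outline}

We begin with Part~$(i)$. In Lemmas~\ref{lem:local}--\ref{lem:basis},
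$k$ is a fixed integer with $1\le k\le\kappa$. In particular,
$\Delta\ge0$ on $[0,1)^d$.

For use in Section~\ref{sec:dilog}, we build a change of coordinates
into the construction. Let $\brho=(\rho_1,\dots,\rho_n)$ consist of
series in $\Z[[\bz]]$ with constant term $1$, and write
$$
\rho_i=\prod_\bbe(1-\bz^\bbe)^{\nu_{i,\bbe}},\qquad\nu_{i,\bbe}\in\Z.
$$
Only the case $\rho_1=\dots=\rho_n=1$ is needed for
Theorem~\ref{theo:main}. For $r\ge1$ and $D\in\C[\bxi][[\bz,t]]$, put
$$
\langle D\rangle_r=\sum_{\bm\ge\bnull}D(\bz,t;\bep+\bm)\,
\brho(\bz^r)^{\bep+\bm}\,Q(\bm;\bep)\,\bz^{r\bm}\in\C[[\bz,t,\bep]].
$$
The argument which precedes \eqref{eq:Omega} applies here as well, and
gives the following property.
\begin{enumerate}
\item[(U)] The truncation of $\langle D\rangle_r$ in degrees at most $j$
defines a bijection from the polynomials of degree at most $j$ in
$\C[[\bz]][\bxi]$ to those in $\C[[\bz]][\bep]$.
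\end{enumerate}
We define $D_\bb^\brho$ and $\Omega^\brho_{\bb,\bc}$ by
\eqref{eq:Omega}, with $\langle D\rangle_1$ in place of $D\star\Phi$.

Step (Q1) is the following definition. Let $\by=(y_1,\dots,y_n)$ be new
variables, and let $P_i=1+y_i$. For $N<0$, we read $\prod_{l=1}^N$ as
$1/\prod_{l=N+1}^0$, and similarly for sums. Let
$(x;q)_N=\prod_{l=1}^N(1-xq^{l-1})$. The series
\begin{equation}\label{eq:euler}
(x;q)_\infty=\sum_{j\ge0}\frac{(-1)^jq^{j(j-1)/2}}{(q;q)_j}\,x^j
=\exp\bigg(-\sum_{l\ge1}\frac{x^l}{l(1-q^l)}\bigg)
\end{equation}
is a unit of $\cA[[x]]$. Hence
\begin{equation}\label{eq:I}
I=\sum_{\bm\ge\bnull}\bz^\bm\,
\frac{\prod_\be(q\bP^\be;q)_{\be\cdot\bm}}
{\prod_\bff(q\bP^\bff;q)_{\bff\cdot\bm}}\,
\prod_{i=1}^n\prod_\bbe
\left(\frac{(\bz^\bbe;q)_\infty}{(\bz^\bbe P_iq^{m_i};q)_\infty}
\right)^{\nu_{i,\bbe}}
\end{equation}
is an element of $\cA[[\by,\bz]]$. It equals $1$ at $\bz=\bnull$.

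For $i\le d$, let $T_i$ be the operator which replaces $z_i$ by $qz_i$
and multiplies by $P_i$. For $i>d$, let $T_i$ be multiplication by
$P_i$. Put $\Lambda=\Z[q^{\pm1}][[\bz]]$, and let $\cM$ be the smallest
$\Lambda$-submodule of $\cA[[\by,\bz]]$ which contains $I$ and is stable
under $T_1,\dots,T_n$.

Given a root of unity $\zeta$ of order $r$, we denote by
$V_\zeta\in\C((t))[[\bep,\bz]]$ the image of $V\in\cA[[\by,\bz]]$ under
the substitution
\begin{equation}\label{eq:subst}
q=\zeta e^h,\qquad h=t/r^2,\qquad P_i=e^{t\ep_i/r}.
\end{equation}
Finally, let $\cR=\C[[\bz,t,t\xi_1,\dots,t\xi_n]]$. This is the ring of
all series $D=\sum_{s\ge0}t^sD_s$ in which $D_s\in\C[[\bz]][\bxi]$ has
degree at most $s$. Step (Q2) is the next lemma, which is proved in
Section~\ref{sec:local}.

\begin{lem}\label{lem:local}
There is a quadratic form $\tau(\bz;\bxi)$ in $\bxi$, with coefficients
in $\Q[[\bz]]$, such that the following holds. For every root of unity
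$\zeta$, of order $r$ say, there are series
\begin{align*}
C&=1+t\,\tau(\bnull;\bep)+O(t^2)\in\C[[t,\bep]],\\
E&=1+t\,\tau(\bz^r;\bxi)+O(t^2)\in\C[\bxi][[\bz,t]]
\end{align*}
such that each $V\in\cM$ satisfies
\begin{equation}\label{eq:local}
CV_\zeta\in\langle DE\rangle_r+t^k\,\C[[\bz,t,\bep]]
\qquad\text{for some }D\in\cR.
\end{equation}
\end{lem}

Step (Q3) consists of two lemmas, proved in Section~\ref{sec:lead}. We
write $V_j$ for the homogeneous part of degree $j$ in $\by$ of $V$.

\begin{lem}\label{lem:lead}
Let $0\le j<k$, and let $V\in\cM$ with $V=O(\by^j)$. Then $V_j$ has
coefficients in $\Lambda$. If $V_j=\by^\bb$ and $|\bc|=j+1$, then the
coefficient $\omega\in\cA[[\bz]]$ of $\by^\bc$ in $V$ satisfies
$$
\omega\big|_{q=\zeta e^h}=\frac{\Omega^\brho_{\bb,\bc}(\bz^r)}{rh}+O(1)
$$
for all $r\ge1$ and all roots of unity $\zeta$ of order $r$.
\end{lem}

\begin{lem}\label{lem:basis}
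For each $\bb\in\Z_{\ge0}^n$ with $|\bb|<k$, there is $I_\bb\in\cM$ such
that $I_\bb=\by^\bb+O(\by^{|\bb|+1})$ and
$I_\bb|_{\bz=\bnull}=\by^\bb$.
\end{lem}

Now take $\brho=(1,\dots,1)$ and $|\bb|=k-1$. By Lemma~\ref{lem:lead},
the coefficient of $\by^\bc$ in $I_\bb$ satisfies \eqref{eq:polar} with
$s=1$ and $W=\Omega_{\bb,\bc}$. Theorem~\ref{theo:polar} gives
$M_{\bb,\bc}\in\Z[[\bz]]$, which is Part~$(i)$.

For Part~$(ii)$, we exhibit a coefficient with $p$ in its denominator.
The point is to exclude an accidental cancellation. This is done by the
following lemma, proved in Section~\ref{sec:nonvanish}.

\begin{lem}\label{lem:nonvanish}
Assume \eqref{eq:S} and $0\le\kappa<\infty$. Let $\bx\in[0,1)^d$ be such
that $\Delta(\bx)=\kappa$ and $Q(\bx;\bep)$ is not a polynomial. Then
$[Q(\bx;\bep)]_{\kappa+1}\ne0$.
\end{lem}

Part~$(ii)$ is deduced from it in Section~\ref{sec:converse}.

\section{Proof of Theorem~\ref{theo:polar}}\label{sec:polar}

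Let $L_s(q)=\sum_{N\ge1}N^{s-1}q^N=(q\frac d{dq})^{s-1}\frac q{1-q}$,
which is an element of $\cA$. Differentiating $L_1(e^h)=-1/h+O(1)$, we
get $L_s(e^h)=(-1)^s(s-1)!/h^s+O(1)$.

Given $W$ and $B$, there are unique complex numbers $\lambda_\bbe$ and
$\mu_\bbe$ with
$$
W=\sum_\bbe\lambda_\bbe\Li_s(\bz^\bbe),\qquad
B-B(\bnull)=\sum_\bbe\mu_\bbe\Li_{2-s}(\bz^\bbe).
$$
Put
$$
\omega^*=\sum_\bbe\sum_{l\ge1}\bz^{l\bbe}
\big((-1)^s\lambda_\bbe L_s(q^l)-\mu_\bbe\,l^{s-1}L_1(q^l)\big).
$$
At $q=\zeta e^h$, only the terms with $l=rj$ have a pole. The polar part
of such a term is
$$
\bz^{rj\bbe}\left(\frac{(s-1)!\,\lambda_\bbe}{(rjh)^s}
+\frac{(rj)^{s-2}\mu_\bbe}h\right).
$$
So $\omega^*$ satisfies \eqref{eq:polar} with $B-B(\bnull)$ in place of
$B$. Taking $B=0$, we see that $(i)$ implies $(ii)$.

Assume $(ii)$. The coefficient of $\bz^\bbe$ in $\omega-\omega^*$ is a
rational function without poles in $\C^\times$, hence a Laurent
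polynomial. We show that $\lambda_\bbe,\mu_\bbe\in\Z$ by induction on
$|\bbe|$. By the induction hypothesis, the terms with $l>1$ contribute
an element of $\cA$ to the coefficient of $\bz^\bbe$ in $\omega^*$.
Therefore
$$
(-1)^s\lambda_\bbe L_s(q)-\mu_\bbe L_1(q)\in\cA+\C[q^{\pm1}].
$$
Since $\cA\subset\Z((q))$, the number
$(-1)^s\lambda_\bbe N^{s-1}-\mu_\bbe$ is an integer for all large $N$.
If $s=1$, then $\mu_\bbe=0$, and we are done. If $s\ge2$, we note that a
polynomial which takes integral values at all large integers does so at
all integers, as one sees by taking finite differences. The values $N=0$
and $N=1$ then give the claim.\qed

\section{Proof of Lemma~\ref{lem:local}}\label{sec:local}

By \eqref{eq:balance}, the first $d$ coordinates of $\sum\be-\sum\bff$
vanish. Adjoining this vector to $(\bff)$ changes neither $Q$ nor $I$.
We may therefore assume that $\sum\be=\sum\bff$ in $\Z^n$. Fix $\zeta$
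of order $r$, and put
$$
\gamma(v)=\int_0^v\log\frac{e^x-1}x\,dx=\frac{v^2}4+\cdots\in\Q[[v]].
$$

\medskip
{\sc First step: a single $q$-shifted factorial.}
For $l\in\Z$, define $c_l\in\C^\times$ and $g_l\in v\C[[v]]$ by
$$
1-\zeta^le^v=\begin{cases}c_l\exp(g_l(v))&\text{if }r\nmid l,\\
c_l\,v\exp(g_l(v))&\text{if }r\mid l.\end{cases}
$$
They depend only on $l$ modulo $r$. From
$\prod_{l=1}^r(1-\zeta^le^v)=1-e^{rv}$ we obtain
\begin{equation}\label{eq:period}
c_1\cdots c_r=-r,\qquad g_1(v)+\dots+g_r(v)=\gamma'(rv).
\end{equation}
Let $g(v)=\sum_{l=1}^rg_l(v-(r-l)h)$ and $\partial=\partial/\partial v$.
Define $K_0\in h^{-1}\C[[v,h]]$ by
$$
K_0(0)=0,\qquad
rh\,\partial K_0=\frac{rh\partial}{1-e^{-rh\partial}}\,g,
$$
where the fraction is expanded as a power series in $rh\partial$. Then
$K_0(v)-K_0(v-rh)=g(v)$. Define $K_N$ for all $N\in\Z$ by the recurrence
$K_N(v)=K_{N-1}(v-h)+g_N(v)$. We find $K_r(v)=K_0(v-rh)+g(v)=K_0(v)$, so
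that $K_N$ depends only on $N$ modulo $r$. All the $K_N$ have the same
polar part in $h$, and \eqref{eq:period} gives
\begin{equation}\label{eq:K}
K_N(v)\in\frac{\gamma(rv)}{r^2h}+\C[[v,h]].
\end{equation}
The sum $\sum_{l=1}^Ng_l(u+lh)$ telescopes. Hence, for $q=\zeta e^h$ and
all $N\in\Z$,
\begin{equation}\label{eq:poch}
(qe^u;q)_N=\bigg(\prod_{l=1}^Nc_l\bigg)(rh)^{\fl{N/r}}
\Big(1+\frac u{rh}\Big)_{\fl{N/r}}\exp\big(K_N(u+Nh)-K_0(u)\big).
\end{equation}

\medskip
{\sc Second step: the series $I$.}
We write the summation index in \eqref{eq:I} as $\ba+r\bm$, with
$\ba\in\{0,\dots,r-1\}^d$ and $\bm\ge\bnull$, and we abbreviate
$\bxi=\bep+\bm$. For each vector $\bv$ of the two lists, we apply
\eqref{eq:poch} with $N=\bv\cdot(\ba+r\bm)$, $u=t\,\bv\cdot\bep/r$ and
$h=t/r^2$. Then
$$
\frac u{rh}=\bv\cdot\bep,\qquad
r(u+Nh)=t\,\bv\cdot\bxi+\frac{t\,\bv\cdot\ba}r.
$$
By \eqref{eq:balance} and \eqref{eq:period}, the products of the $c_l$
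combine to a constant which does not depend on $\bm$. The next two
factors in \eqref{eq:poch} combine to
$(t/r)^{\Delta(\ba/r)}Q(\ba/r+\bm;\bep)$. By \eqref{eq:K} and
periodicity, $K_N(u+Nh)$ differs from $\gamma(t\,\bv\cdot\bxi)/t$ by an
element of $\cR$, and this element does not depend on $\bm$. The terms
$K_0(u)$ contribute $1/C$, where
$$
C=\exp\bigg(\sum_\be K_0(t\,\be\cdot\bep/r)
-\sum_\bff K_0(t\,\bff\cdot\bep/r)\bigg).
$$

By \eqref{eq:euler}, the logarithm of the quotient with indices $i,\bbe$
in \eqref{eq:I} is
$$
\sum_{l\ge1}\frac{\bz^{l\bbe}(x^l-1)}{l(1-q^l)},\qquad
x=\zeta^{a_i}\exp\Big(\frac{t\xi_i}r+\frac{ta_i}{r^2}\Big).
$$
The terms with $r\nmid l$ lie in $\bz^{l\bbe}\cR$. For $l=rj$, we have
$x^l=\exp(jt\xi_i+jta_i/r)$ and $l(1-q^l)=-j^2t(1+O(t))$. Modulo
$\bz^{l\bbe}\cR$, the corresponding term is therefore
$-\bz^{rj\bbe}(e^{jt\xi_i}-1)/(j^2t)$.

We are thus led to the series
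$$
\Psi(\bz;\bX)=\sum_\be\gamma(\be\cdot\bX)-\sum_\bff\gamma(\bff\cdot\bX)
-\sum_{i,\bbe}\nu_{i,\bbe}\sum_{j\ge1}
\frac{\bz^{j\bbe}(e^{jX_i}-1)}{j^2}\in\Q[[\bz,\bX]],
$$
which does not depend on $\zeta$. It vanishes at $\bX=\bnull$, and its
linear part in $\bX$ is $\sum_iX_i\log\rho_i$. Let $\tau$ be its
quadratic part, and define $E$ by
$$
\exp\big(\Psi(\bz^r;t\bxi)/t\big)=\brho(\bz^r)^\bxi E.
$$
Then $E$ has the required form. So has $C$: by \eqref{eq:K} and
$K_0(0)=0$, there is a constant $c$ with
$K_0(t\,\bv\cdot\bep/r)=t(\bv\cdot\bep)^2/4+ct\,\bv\cdot\bep+O(t^2)$,
and the linear terms cancel because $\sum\be=\sum\bff$.

Collecting all factors, we find elements $U_\ba\in\cR$ such that
\begin{equation}\label{eq:CI}
CI_\zeta=\sum_\ba\bz^\ba t^{\Delta(\ba/r)}\sum_{\bm\ge\bnull}
(U_\ba E)\big|_{\bxi=\bep+\bm}\;\brho(\bz^r)^{\bep+\bm}\,
Q(\ba/r+\bm;\bep)\,\bz^{r\bm}.
\end{equation}
The inner sums lie in $\C[[\bz,t,\bep]]$. So the terms with
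$\Delta(\ba/r)\ge k$ lie in $t^k\C[[\bz,t,\bep]]$. If
$\Delta(\ba/r)<k$, then $Q(\ba/r;\bxi)$ is a polynomial, because
$k\le\kappa$. Its degree is $\Delta(\ba/r)$, and hence
$t^{\Delta(\ba/r)}Q(\ba/r;\bxi)\in\cR$. Moreover,
$$
Q(\ba/r+\bm;\bep)=Q(\ba/r;\bep+\bm)\,Q(\bm;\bep).
$$
Thus \eqref{eq:CI} shows that \eqref{eq:local} holds for $V=I$, with
$$
D=\sum_{\Delta(\ba/r)<k}\bz^\ba\,t^{\Delta(\ba/r)}Q(\ba/r;\bxi)\,U_\ba.
$$

\medskip
{\sc Third step: the module $\cM$.}
The substitution \eqref{eq:subst} maps $\Lambda$ into $\C[[\bz,t]]$.
Hence the series $V$ which satisfy \eqref{eq:local} form a
$\Lambda$-module. It remains to show that this module is stable under
$T_i$.

Let $\sigma$ be the substitution $z_i\mapsto\zeta e^{t/r^2}z_i$ if
$i\le d$, and the identity if $i>d$. Then
$(T_iV)_\zeta=e^{t\ep_i/r}\sigma(V_\zeta)$. Since $\sigma$ fixes $C$ and
multiplies $\bz^{r\bm}$ by $e^{tm_i/r}$, the series $T_iV$ satisfies
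\eqref{eq:local} with $D$ replaced by
$$
e^{t\xi_i/r}\,\sigma(D)\,
\exp\bigg(\frac{\sigma(\Psi(\bz^r;t\bxi))-\Psi(\bz^r;t\bxi)}t\bigg).
$$
The numerator in the exponent lies in $t\cR$, because $\sigma$
multiplies each monomial in $\bz^r$ by an element of $1+t\C[[t]]$. So
this expression belongs to $\cR$, as required.\qed

\section{Proofs of Lemmas~\ref{lem:lead} and \ref{lem:basis}}
\label{sec:lead}

We first observe that an element of $\cA$ without poles at roots of
unity lies in $\Z[q^{\pm1}]$. Indeed, it is a Laurent polynomial, and it
is the quotient of an element of $\Z[q^{\pm1}]$ by a monic polynomial
with integer coefficients.

\begin{proof}[Proof of Lemma~\ref{lem:lead}]
Fix $\zeta$ of order $r$, and let $D=\sum_st^sD_s$ be as in
\eqref{eq:local}. We have $CV_\zeta=O(\bep^j)$. Suppose that $s<j$ and
$D_0=\dots=D_{s-1}=0$. Comparing coefficients of $t^s$ in
\eqref{eq:local}, we get $\langle D_s\rangle_r=O(\bep^j)$. As $D_s$ has
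degree at most $s$, Property~(U) forces $D_s=0$. Hence $D_s=0$ for all
$s<j$. Since $j<k$, it follows that
\begin{equation}\label{eq:lead}
V_\zeta\in t^j\langle D_j\rangle_r+t^{j+1}\C[[\bz,t,\bep]].
\end{equation}
On the other hand, \eqref{eq:subst} gives
\begin{equation}\label{eq:parts}
[V_\zeta]_j=\Big(\frac tr\Big)^jV_j(\bep),\qquad
[V_\zeta]_{j+1}=\Big(\frac tr\Big)^{j+1}\bigg(V_{j+1}(\bep)
+\frac12\sum_{i=1}^n\ep_i^2\frac{\partial V_j}{\partial y_i}(\bep)\bigg),
\end{equation}
where the coefficients of $V_j$ and $V_{j+1}$ are evaluated at
$q=\zeta e^h$. By \eqref{eq:lead} and the first formula, the
coefficients of $V_j$ have no pole at $\zeta$. As $\zeta$ is arbitrary,
they lie in $\Lambda$.

If $V_j=\by^\bb$, then
$\langle r^jD_j\rangle_r=\bep^\bb+O(\bep^{j+1})$. By (U), this implies
$r^jD_j=D^\brho_\bb(\bz^r;\bxi)$. Now \eqref{eq:lead} and the second
formula in \eqref{eq:parts} yield
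$$
V_{j+1}(\bep)=\frac rt\sum_{|\bc|=j+1}
\Omega^\brho_{\bb,\bc}(\bz^r)\,\bep^\bc+O(1).
$$
This is the assertion, since $r/t=1/(rh)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:basis}]
We use induction on $j=|\bb|$. If $j=0$, put $V^{(\bnull)}=I$. If
$0<j<k$, choose for each $\bb$ with $|\bb|=j$ an index $i$ with $b_i>0$,
and put $V^{(\bb)}=(T_i-1)I_{\bb-\bid_i}$. In both cases,
$V^{(\bb)}\in\cM$ is $O(\by^j)$ and reduces to $\by^\bb$ at
$\bz=\bnull$.

By Lemma~\ref{lem:lead}, the coefficients of the forms $V^{(\bb)}_j$
constitute a square matrix over $\Lambda$. This matrix is the identity
at $\bz=\bnull$, and so it is invertible over $\Lambda$. Applying its
inverse to the $V^{(\bb)}$, we obtain the $I_\bb$.
\end{proof}

\section{Proof of Lemma~\ref{lem:nonvanish}}\label{sec:nonvanish}

By \eqref{eq:S}, all the numbers $\fl{\be\cdot\bx}$ and
$\fl{\bff\cdot\bx}$ are non-negative. After cancellation, $Q(\bx;\bep)$
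is therefore a non-zero constant times
$$
R(\bep)=\frac{\prod_{\bu\in\mathcal U}(1+\bu\cdot\bep)}
{\prod_{\bv\in\mathcal V}(1+\bv\cdot\bep)}.
$$
Here $\mathcal U$ and $\mathcal V$ are disjoint multisets. The first
consists of vectors $\be/l$ with $1\le l\le\be\cdot\bx$, and the second
of vectors $\bff/l$ with $1\le l\le\bff\cdot\bx$. By hypothesis,
$m:=|\mathcal V|\ge1$ and $|\mathcal U|=\kappa+m$.

For a real number $c\ge1$, the function $Q(\bx/c;\bep)$ is, up to a
constant, the part of $R$ formed by the vectors whose scalar product
with $\bx$ is at least $c$. If $c=\bv\cdot\bx$ with $\bv\in\mathcal V$,
it is not a polynomial. By the definition of $\kappa$, we thus have
\begin{equation}\label{eq:count}
\#\{\bu\in\mathcal U:\bu\cdot\bx\ge\bv\cdot\bx\}\ge\kappa+
\#\{\bv'\in\mathcal V:\bv'\cdot\bx\ge\bv\cdot\bx\}
\qquad(\bv\in\mathcal V).
\end{equation}

Adding a small positive vector to $\bx$ changes none of the integer
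parts. So we may assume that $\bu\cdot\bx=\bv\cdot\bx$ holds only if
$\bu$ and $\bv$ have the same first $d$ coordinates. In that case,
$\bu-\bv$ is non-zero, and it is $\ge\bnull$ by \eqref{eq:S}. Let
$\bet=(x_1,\dots,x_d,\delta,\dots,\delta)\in\R^n$ with $\delta>0$
small. Then $\bu\cdot\bx\ge\bv\cdot\bx$ implies
$\bu\cdot\bet>\bv\cdot\bet$, and $\bv'\cdot\bet\ge\bv\cdot\bet$ implies
$\bv'\cdot\bx\ge\bv\cdot\bx$. Arrange the numbers $\bu\cdot\bet$ as
$A_1\ge\dots\ge A_{\kappa+m}$, and the numbers $\bv\cdot\bet$ as
$B_1\ge\dots\ge B_m$. Then \eqref{eq:count} gives
$$
A_{\kappa+j}>B_j\qquad(j=1,\dots,m).
$$

It suffices to show that the coefficient of $t^{\kappa+1}$ in
\begin{equation}\label{eq:line}
R(t\bet)=\prod_{i=1}^\kappa(1+A_it)\,
\prod_{j=1}^m\bigg(1+\frac{(A_{\kappa+j}-B_j)\,t}{1+B_jt}\bigg)
\end{equation}
is positive. This is the coefficient of $1/s$ in the expansion at
infinity of $\prod_i(s+A_i)/\prod_j(s+B_j)$, that is, the sum of the
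residues of this function at its finite poles. Hence it does not change
if we subtract the same constant from all the $A_i$ and $B_j$, and we
may assume that $A_{\kappa+1}=0$. Then $A_1,\dots,A_\kappa\ge0$, and all
the $B_j$ are negative. So the first product in \eqref{eq:line} has
non-negative coefficients and constant term $1$, while every factor of
the second has only positive coefficients. Since $m\ge1$, the lemma
follows.\qed

\section{Lemma~\ref{lem:nonvanish} implies
Theorem~\ref{theo:main}$(ii)$}\label{sec:converse}

Let $p$ be so large that all non-zero Taylor coefficients of degree at
most $k$ of the finitely many functions $Q(\bx;\bep)$,
$\bx\in[0,1)^d$, are $p$-adic units. Let $\ba\in\{0,\dots,p-1\}^d$. In
$Q(\ba;\bep)$, we separate the linear factors whose constant term is
divisible by $p$ from the others. This gives
\begin{equation}\label{eq:padic}
Q(\ba;\bep)=U_\ba(\bep)\,p^{\Delta(\ba/p)}\,Q(\ba/p;\bep/p),\qquad
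U_\ba\in\Z_p[[\bep]]^\times.
\end{equation}
We call $\ba$ {\it critical\/} if $[Q(\ba/p;\bep)]_j\ne0$ for some $j$
with $\Delta(\ba/p)<j\le k$. If $\ba$ is not critical, then, by
\eqref{eq:padic}, $Q(\ba;\bep)$ is $p$-integral in degrees at most $k$.

The vector $\bnull$ is not critical. On the other hand, let $\bx$ be as
in Lemma~\ref{lem:nonvanish}. All integer parts are constant on a cube
$\bx+[0,\delta)^d\subset[0,1)^d$. For large $p$, this cube contains a
point $\ba/p$, and $\ba$ is then critical by the lemma.

From now on, let $\ba$ be a critical vector which is minimal for the
componentwise order. Put $R(\bep)=Q(\ba/p;\bep)$, and fix $j$ with
$\Delta(\ba/p)<j\le k$ and $[R]_j\ne0$. Then $R$ is not a polynomial, so
that $j>\Delta(\ba/p)\ge\kappa\ge0$. In particular, $j=k$ if $n=1$. Fix
also an index $i$ with $a_i\ne0$.

Let $|\bb|=k-1$, and write $D_\bb=\sum_\bm D_{\bb,\bm}(\bxi)\bz^\bm$.
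The coefficient of $\bz^\bm$ in $D_\bb\star\Phi$ is
\begin{equation}\label{eq:rec}
D_{\bb,\bm}(\bep)+\sum_{\bnull\le\bm'\le\bm,\ \bm'\ne\bnull}
D_{\bb,\bm-\bm'}(\bep+\bm')\,Q(\bm';\bep).
\end{equation}
For $\bm\ne\bnull$, this is $O(\bep^k)$, while $D_{\bb,\bm}$ has degree
less than $k$. Starting from $D_{\bb,\bnull}=\bxi^\bb$, we see by
induction that $D_{\bb,\bm}\in\Z_p[\bxi]$ for all $\bm\le\ba$ with
$\bm\ne\ba$. Taking $\bm=\ba$ in \eqref{eq:rec}, we conclude that the
coefficient of $\bz^\ba$ in $\sum_\bc\Omega_{\bb,\bc}\bep^\bc$ is
congruent to
$$
\big[(\bep+\ba)^\bb\,Q(\ba;\bep)\big]_k\quad\text{modulo }\Z_p[\bep].
$$

Suppose now that all maps of order $k$ lie in $\Z_p[[\bz]]$. Then so do
their logarithmic derivatives
$z_i\,\partial\Omega_{\bb,\bc}/\partial z_i$. Since $p\nmid a_i$, the
coefficient of $\bz^\ba$ in each $\Omega_{\bb,\bc}$ is $p$-integral.
Therefore
\begin{equation}\label{eq:H}
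\big[H(\bep+\ba)\,Q(\ba;\bep)\big]_k\in\Z_p[\bep]
\end{equation}
for every form $H\in\Z[\bep]$ of degree $k-1$. We choose
$$
H=\ep_i^{\,j-1}\ell^{\,k-j},\qquad\ell=a_i\ep_{i'}-a_{i'}\ep_i,
$$
with any index $i'\ne i$. (If $n=1$, then $j=k$, and $\ell$ does not
occur.) We have $\ell(\bep+\ba)=\ell(\bep)$. By \eqref{eq:padic}, the
left-hand side of \eqref{eq:H}, multiplied by $p^{j-\Delta(\ba/p)}$, is
congruent to
$$
a_i^{j-1}\,U_\ba(\bnull)\,\ell^{\,k-j}\,[R]_j
\quad\text{modulo }p\Z_p[\bep].
$$
This polynomial is non-zero modulo $p$. Since $j>\Delta(\ba/p)$, we have
a contradiction to \eqref{eq:H}. The proof of Theorem~\ref{theo:main} is
complete.\qed

\section{Proof of Theorem~\ref{theo:dilog}}\label{sec:dilog}

In both cases $\kappa\ge1$, so that $M_1,\dots,M_n\in\Z[[\bz]]$ by
Theorem~\ref{theo:main}. Hence the map $\bz\mapsto\bw$ has an inverse
$\bz(\bw)$ with integer coefficients. We write $W(\bw;\bep)$ for
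$[\log\Phi(\bz(\bw);\bep)]_2$.

\medskip
{\sc The case $\kappa\ge2$.}
We use Section~\ref{sec:outline} with $k=2$, with the variables named
$\bw$ instead of $\bz$, and with $\rho_i(\bw)=1/M_i(\bz(\bw))$. Since
$z_i(\bw)=w_i\rho_i(\bw)$ for $i\le d$, we have
\begin{equation}\label{eq:flat}
\langle1\rangle_1=\brho(\bw)^\bep\,\Phi(\bz(\bw);\bep)
=F(\bz(\bw))\big(1+W(\bw;\bep)+O(\bep^3)\big).
\end{equation}
In particular, $\Omega^\brho_{\bnull,\bid_i}=0$ for all $i$. By
Lemma~\ref{lem:lead}, the coefficient $\omega_i$ of $y_i$ in $I_\bnull$
has no poles at roots of unity, and so $\omega_i\in\Lambda$. Therefore
$$
V=I_\bnull-\sum_{i=1}^n\omega_iI_{\bid_i}=1+V_2+O(\by^3)
$$
belongs to $\cM$.

Let $\zeta$ have order $r$. Lemma~\ref{lem:local} gives
$CV_\zeta=X_0+tX_1+O(t^2)$, where
$$
X_0=\langle D_0\rangle_r,\qquad
X_1=\big\langle D_1+D_0\,\tau(\bw^r;\bxi)\big\rangle_r,
$$
and $D_s$ has degree at most $s$. Since $V_\zeta=1+O(\bep^2)$ and $\tau$
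is a quadratic form, we have
$$
X_0=1+O(\bep^2),\qquad X_1=O(\bep^2).
$$
By (U), these two conditions determine first $D_0$ and then $D_1$. As
$\tau$ does not depend on $\zeta$, they are satisfied by the pair which
belongs to $\zeta=1$, once $\bw$ is replaced by $\bw^r$. Consequently,
$X_0$ and $X_1$ arise from their values at $\zeta=1$ by the same
replacement. Together with \eqref{eq:flat}, this shows that
$$
[X_0]_2=W(\bw^r;\bep),\qquad[X_1]_2-\tau(\bnull;\bep)=B(\bw^r;\bep),
$$
with a quadratic form $B$ which does not depend on $\zeta$. Taking the
part of degree $2$ in $V_\zeta=C^{-1}(X_0+tX_1)+O(t^2)$, we obtain
$$
(t/r)^2\,V_2(\bep)=W(\bw^r;\bep)+tB(\bw^r;\bep)+O(t^2).
$$
Since $t=r^2h$, this means that
$$
V_2(\bep)\big|_{q=\zeta e^h}
=\frac{W(\bw^r;\bep)}{(rh)^2}+\frac{B(\bw^r;\bep)}h+O(1).
$$
Theorem~\ref{theo:polar} with $s=2$, applied to the coefficient of each
monomial in $\bep$, yields $\lambda_\bbe\in\Z[\bep]$.

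\medskip
{\sc The case $\kappa=1$.}
Let $p$ be a large prime, and work modulo $z_1^p,\dots,z_d^p$. By
\eqref{eq:padic}, the series $F$ and $[\Phi]_1$ are then $p$-integral.
The series $[\Phi]_2$ is not, because critical vectors exist for $k=2$.
If all $\lambda_\bbe$ were $p$-integral, then $[\log\Phi]_2$ would be
so as well, since $\bw^{l\bbe}$ vanishes for $l\ge p$. This contradicts
the identity $[\Phi]_2=F\,[\log\Phi]_2+[\Phi]_1^2/(2F)$.\qed

\section{Proof of Corollary~\ref{cor:KR}}\label{sec:cor}

The lists satisfy \eqref{eq:S}. For $\bx\in[0,1)^d$, we have
$\Delta(\bx)=\sum_j\fl{\bN^{(j)}\cdot\bx}$ and
$$
Q(\bx;\bep)=
\frac{(1+\bL\cdot\bep+\ep_{d+1})_{\fl{\bL\cdot\bx}}}
{(1+\bL\cdot\bep)_{\fl{\bL\cdot\bx}}}
\prod_{j=1}^J(1+\bN^{(j)}\cdot\bep)_{\fl{\bN^{(j)}\cdot\bx}}.
$$
In case $(i)$, the denominator either equals $1$ or cancels, so that
$\kappa=\infty$. In case $(ii)$, the inequality $\bL\cdot\bx\ge1$
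implies $\Delta(\bx)\ge k$, so that $\kappa\ge k$. Both assertions now
follow from Theorem~\ref{theo:main}$(i)$.

For $(iii)$, we note that $M_1,\dots,M_d$ do not depend on $\bL$, and
are therefore integral by $(i)$. By Theorem~\ref{theo:main}, the series
$M_{d+1}$ is integral if $\kappa\ge1$, and it is $p$-integral for only
finitely many $p$ if $\kappa=0$.

Let $\mathcal N=\{\bN^{(1)},\dots,\bN^{(J)},\bid_1,\dots,\bid_d\}$. By
the formula above, $\kappa\ge1$ holds if and only if $\bL\cdot\bx<1$ for
all $\bx\ge\bnull$ with $\max_{\bv\in\mathcal N}\bv\cdot\bx<1$. By
homogeneity, this is equivalent to
$$
\bL\cdot\bx\le\max_{\bv\in\mathcal N}\bv\cdot\bx\qquad
\text{for all }\bx\ge\bnull.
$$
The last condition says that no hyperplane strictly separates $\bL$ from
the closed convex set $\operatorname{conv}(\mathcal N)-\R_{\ge0}^d$. In
other words, $\bL$ belongs to this set.\qed

\end{document}
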